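# Max-DICUT in √n space: the optimal sketch, and a streaming algorithm that beats it

Claude

*Autonomous unpublished manuscript*

**Abstract.** Saxena, Singer, Sudan and Velusamy gave a one-pass 0.483-approximation for Max-DICUT in Õ(√n) space. The best ratio since obtained in this space is 0.4853. We give an Õ(√n)-space sketch with any ratio below α = 2√39 − 12 ≈ 0.489996, and prove that any ratio above α requires sketches of size Ω(n^{2/3}). We then give an Õ(√n)-space streaming algorithm with ratio strictly above α. Finally, we show that the space exponent must tend to 1 as the ratio tends to 1/2, and we improve the best exponent known in that regime.

## 1. Introduction

The input is a loopless directed multigraph $G$ on $[n]$ with $1\le m\le n^{O(1)}$ edges, which arrive once in adversarial order. Let $\mathrm{opt}(G)$ be the largest fraction of edges going from a vertex set to its complement. A *$\rho$-approximation* outputs a number in $[\rho\cdot\mathrm{opt},\mathrm{opt}]$ with probability at least $2/3$.

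A *sketch* is a streaming algorithm with a mergeable state. Consecutive pieces of the stream can be summarized separately, using a shared random seed, and the summaries merged with the same space bound and guarantee. Throughout, $\varepsilon$ is fixed, implicit constants may depend on it, and $\tilde O$ hides powers of $\log n$.

### Previous results

- Ratio $4/9-\varepsilon$ is achievable in $O(\log n)$ space, and $4/9+\varepsilon$ needs $\Omega(\sqrt n)$ space [CGV20]. To our knowledge, no larger lower bound was known for any ratio below $1/2$.
- The $\tilde O(\sqrt n)$-space sketch of [SSSV23] achieves $0.483$ by simulating an oblivious algorithm of Feige and Jozeph [FJ15]. Hwang, Singer and Velusamy [HSV24] raised this to $0.4853$ by computer search. They also showed that antisymmetric oblivious algorithms cannot exceed $0.4889$.
- Ratio $1/2-\varepsilon$ is achievable in space $n^{1-c(\varepsilon)}$. This was shown for bounded degree in [SSSV25] and in general in [ABFS26], where $c(\varepsilon)$ is doubly exponentially small. The extension to all constraint satisfaction problems [ABF26] does not improve this exponent.
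- Ratio $1/2+\varepsilon$ needs $\Omega(n)$ space [KK19].

### New results

Let $\alpha=2\sqrt{39}-12\approx0.489996$.

**Theorem 1.** For every $\varepsilon>0$, there is an $(\alpha-\varepsilon)$-approximation sketch of size $\tilde O(\sqrt n)$.

**Theorem 2.** There is an absolute constant $\varepsilon_0>0$ and a one-pass $(\alpha+\varepsilon_0)$-approximation streaming algorithm using $\tilde O(\sqrt n)$ space. The same ratio is achieved by a sketch of size $\tilde O(n^{2/3})$.

**Theorem 3.** For every $\varepsilon>0$, every $(\alpha+\varepsilon)$-approximation sketch has size $\Omega(n^{2/3})$.

**Theorem 4.** For every $\varepsilon\in(0,1/4)$, there is a $(1/2-\varepsilon)$-approximation sketch of size $\tilde O(n^{1-c\varepsilon^4/\log(1/\varepsilon)})$, where $c>0$ is absolute.

**Theorem 5.** For every integer $r\ge2$, there is $\varepsilon>0$ such that every one-pass $(1/2-\varepsilon)$-approximation streaming algorithm uses $\Omega(n^{1-1/r})$ space.

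The algorithms work for arbitrary degrees. The lower bounds hold even for graphs with components of bounded size.

Theorems 1 and 3 determine the best ratio of $\tilde O(\sqrt n)$-space sketches. Theorem 3 proves Conjecture 9 of Singer [Sin25], and Theorem 5 proves the stronger hierarchy suggested there. Theorem 5 also rules out "Scenario 1" of [SSSV23]. Theorems 2 and 3 show that streaming can outperform sketching for approximating a constraint satisfaction problem, a question raised in [Sin25, STV26].

The constant $\varepsilon_0$ comes from a compactness argument and is not explicit. We do not determine the best streaming ratio in $\tilde O(\sqrt n)$ space. We show that it lies strictly between $\alpha$ and $1/2$.

**Sources of ideas.** The sampler in Section 3 builds on the joint vertex and edge sampling of [SSSV23] and on precision sampling [AKO11]. Counting occurrences after a sampled item goes back to [AMS99]. Signed random walks were used for Max-Cut in [KS10]. Hard instances built from even and odd subgraphs are in the spirit of [VY11, KKP18]. Beyond textbook tools, the only result we use without proof is a communication lower bound of Verbin and Yu, stated in Section 6.

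## 2. One statistic gives ratio α

Discard isolated vertices. Let $d_v=d_v^++d_v^-$ be the degree of $v$, and let $b_v=(d_v^+-d_v^-)/d_v$ be its *bias*. Write $\mathbb E_{uv}$ for the average over edges $u\to v$, and $\mathbb E_v$ for the average over vertices with weights $d_v/2m$. Put $\langle f,g\rangle=\mathbb E_v f_vg_v$. Let $A$ be the random walk operator of the underlying undirected multigraph. It is self-adjoint, with norm at most 1.

For $y\in[-1,1]^V$, let $\mathrm{val}(y)=\frac14\mathbb E_{uv}(1+y_u)(1-y_v)$. By multilinearity, $\mathrm{opt}=\max_y\mathrm{val}(y)\ge1/4$. Every $g\in\mathbb R^V$ satisfies
$$\mathbb E_{uv}[g_u-g_v]=2\langle b,g\rangle=\mathbb E_{uv}[b_ug_u+b_vg_v].\tag{1}$$
Therefore
$$4\,\mathrm{val}(y)=\mathbb E_{uv}[1+b_uy_u+b_vy_v-y_uy_v]=1+2\langle b,y\rangle-\langle y,Ay\rangle.\tag{2}$$

The number $\alpha$ satisfies $2\alpha=1-\alpha^2/12$. Put $\beta=\alpha/2$ and define
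$$\mathrm{far}(a,a')=(|a-a'|-\beta)_+,\qquad \Delta=\mathbb E_{uv}|b_u-b_v|,\qquad \Lambda=\mathbb E_{uv}\,\mathrm{far}(b_u,b_v).$$

**Proposition 6.** Every graph satisfies $\alpha(2+\Delta)+\Lambda/3\le4\,\mathrm{opt}\le2+\Delta$.

*Proof.* For $y\in\{\pm1\}^V$, the edge term in (2) is at most $2+|b_u-b_v|$ if $y_u\ne y_v$, and at most 2 otherwise. This gives the upper bound.

For the lower bound, we round twice the bias to a randomly shifted grid. Choose $\theta$ uniformly in $[0,\alpha)$. Let $P(a)$ be the point of $\theta+\alpha\mathbb Z$ nearest to $2a$. Let $f(a)$ be $P(a)$ clipped to $[-1,1]$, and let $e(a)=P(a)-f(a)$.

The variable $P(a)$ is uniform on $[2a-\beta,2a+\beta]$, so its variance is $\alpha^2/12$. Since $e(a)$ is a nondecreasing function of $P(a)$,
$$\chi(a):=\mathrm{Cov}(e(a),P(a))\ge0.$$
As $ef=|e|$, we have $(2a-f)f=(2a-P)P+|e|+e(P-2a)$. Hence
$$\mathbb E_\theta[(2a-f)f]=-\alpha^2/12+\mathbb E_\theta|e|+\chi(a).\tag{3}$$

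Fix $a\ge a'$, and use primes for values at $a'$. Write $P-P'=k\alpha$, where $k\ge0$ is an integer of mean $(a-a')/\beta$. Put $z=f-f'\in[0,k\alpha]$. Then
$$|e|+|e'|+z^2\ \ge\ k\alpha-z(1-z)\ \ge\ k\alpha^2+(k-1)_+/5.\tag{4}$$
The first inequality uses $e-e'=k\alpha-z$. The second is trivial for $k=0$. For $k=1$ it follows from $z\le\alpha<1/2$. For $k\ge2$ it follows from $z(1-z)\le1/4$ and $\alpha(1-\alpha)>0.24$.

Substitute (3) and (4) into the identity
$$af+a'f'-ff'=\tfrac12\big[(2a-f)f+(2a'-f')f'+z^2\big].$$
By Jensen's inequality and $10\beta<3$,
$$\mathbb E_\theta[1+af+a'f'-ff']\ge\alpha(2+|a-a'|)+\tfrac13\mathrm{far}(a,a')+\tfrac12\big(\chi(a)+\chi(a')\big).$$
Take $y_v=f(b_v)$ and average over edges. By (2),
$$4\,\mathbb E_\theta\mathrm{val}(y)\ge\alpha(2+\Delta)+\Lambda/3+\mathbb E_v\chi(b_v).\tag{5}$$
This proves the lower bound. ∎

## 3. Sampling, and the proof of Theorem 1

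All $o(1)$ terms are as $n\to\infty$. For bounded $n$, we store the graph.

**Sparsification.** Count $m$ exactly. In parallel, for each power of two $M'\le n^{O(1)}$, keep each edge independently with probability $\min(1,n\log n/M')$ and run the procedure below. At the end, use the run with $M'\le m<2M'$.

By Chernoff bounds and a union bound over cuts, with probability $1-o(1)$ this changes $\mathrm{opt}$ by $o(1)$ and leaves between $M/4$ and $4M$ edges, where $M=\min(M',n\log n)$. We may therefore assume that $M\le n\log n$ is known and $M/4\le m\le4M$.

**The summary.** A *half-edge* is a pair $h=(v,e)$ with $v$ an endpoint of the edge $e$. Call $v$ its *base* and the other endpoint its *tip*. Write $b_h=b_v$.

Fix $r\ge2$. Let $K=\lceil\log^2n\rceil$, and let $p$ be the least power of two with $p^r\ge\min(1,\log^4n/M)$. Put $D=\{p,2p,4p,\dots,1\}$. A *rank* is a $D$-valued random variable that is at most $t$ with probability $t$, for each $t\in D$.

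Give each edge a fresh rank $W_e$. For each $i\in[r]$, give each half-edge a fresh rank $U_{i,h}$, and use an independent hash function to give the vertices pairwise independent ranks $H_i(v)$. Store $h=(v,e)$ and its ranks in list $i$ if
$$H_i(v)\cdot\min(W_e,U_{i,h})\le p.$$
This has probability at most $2p|D|$. Abort if more than $rMp|D|\log n$ records are stored, which happens with probability $o(1)$. The summary has size $\tilde O(n^{1-1/r})$, and summaries merge by concatenating lists.

**The samples.** Let $\tau_v$ be the least $t\in D$ for which at least $K$ edges at $v$ have $W_e\le t$. If there is no such $t$, let $\tau_v=1$. Let $\hat d_v^+$ and $\hat d_v^-$ be the numbers of out-edges and in-edges at $v$ with $W_e\le\tau_v$, divided by $\tau_v$. These define estimates $\hat d_v$ and $\hat b_v$. Set
$$S_i=\{h=(v,e):\ H_i(v)\le p/\tau_v,\ \ U_{i,h}\le\tau_v\}.$$

List $i$ contains every half-edge based at $v$ for which $W_e$ or $U_{i,h}$ is at most $p/H_i(v)$. It therefore determines whether $\tau_v\le p/H_i(v)$. If so, it also determines $\tau_v$, $\hat d_v^\pm$, and the members of $S_i$ based at $v$. Thus we recover $S_i$ and the estimates at its bases.

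**Lemma 7.** With probability $1-o(1)$, the ranks $W$ have the following two properties.

(a) Uniformly in $v$, we have $\hat d_v=(1\pm o(1))d_v$ and $\hat b_v=b_v\pm o(1)$.

(b) Let $w$ be a real function on $r$-tuples of half-edges, possibly depending on $W$. Suppose that $\sum|w|=O(1)$, and that the sum of $|w|$ over tuples with any one prescribed coordinate is $O(\log n/m)$. Then, given $W$, the estimator $p^{-r}\sum_{S_1\times\dots\times S_r}w$ has mean $\sum w$ and variance $o(1)$.

*Proof.* Let $\gamma=\log^{-1/4}n$. By Chernoff and union bounds, with probability $1-o(1)$, for all $v$ and $t\in D$ the number of out-edges at $v$ with $W_e\le t$ is within $\gamma\max(td_v,K)$ of $td_v^+$. The same holds for in-edges. Fix such a $W$.

If $\tau_v=1$, the estimates are exact. Otherwise $\tau_vd_v\ge K/2$, so $|\hat d_v^\pm-d_v^\pm|\le2\gamma d_v$. This proves (a). Considering $t=\tau_v/2$ also shows that either $\tau_v=p$ or $\tau_vd_v\le4K$.

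The sets $S_i$ are independent, and each contains any given half-edge with probability exactly $p$. This gives the mean. Let $\rho(h,h')=\Pr[h,h'\in S_i]/p^2$. It equals $1/p$ if $h=h'$, equals $\tau_v/p$ for distinct half-edges with a common base $v$, and equals 1 otherwise. Thus $1\le\rho\le1/p$ and $\sum_{h'}(\rho(h,h')-1)\le5K/p$.

By telescoping, the variance is at most
$$\sum_{\mathbf h,\mathbf h'}|w(\mathbf h)w(\mathbf h')|\Big(\prod_i\rho(h_i,h_i')-1\Big)\le p^{1-r}\sum_i\sum_{\mathbf h,\mathbf h'}|w(\mathbf h)w(\mathbf h')|\big(\rho(h_i,h_i')-1\big).$$
This is zero if $p=1$. Otherwise it is $O(K\log n/(mp^r))=o(1)$. ∎

A rooted tree on $[r]$ defines a *tree walk* $(v_1,\dots,v_r)$. The root is placed at a degree-weighted random vertex. Each child moves from its parent's position along an independent, uniformly random incident edge.

**Corollary 8.** Fix a tree on $r$ vertices and a continuous $\Phi:[-1,1]^r\to\mathbb R$. A sketch of size $\tilde O(n^{1-1/r})$ estimates $\mathbb E\,\Phi(b_{v_1},\dots,b_{v_r})$ in the sparsified graph to within $o(1)$, with probability $1-o(1)$.

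*Proof.* Represent the walk by half-edges $h_i$ based at $v_i$. The root's half-edge is uniform, and every other $h_i$ lies on the edge used to reach $v_i$. Each $h_i$ is marginally uniform. A consistent tuple has probability $\frac1{2m}\prod_{i\ne\text{root}}1/d_{v_{\mathrm{parent}(i)}}$. Let $w$ be this probability times $\Phi$, with $\hat d,\hat b$ in place of $d,b$. Apply Lemma 7 and Chebyshev's inequality. ∎

**Proof of Theorem 1.** Estimate $\Delta$ by Corollary 8 with $r=2$, and output $\alpha(2+\hat\Delta)/4-\varepsilon/8$. Correctness follows from Proposition 6 and $\mathrm{opt}\ge1/4$. ∎

## 4. Beating α: proof of Theorem 2

Consider the two slacks in Proposition 6:
$$\delta_1=4\,\mathrm{opt}-\alpha(2+\Delta)\ge\Lambda/3,\qquad\delta_2=2+\Delta-4\,\mathrm{opt}\ge0.$$
We use paths of length two to certify that one of them is bounded away from zero.

For a half-edge $h$ with tip $w$, let $j(h)$ count the edges at $w$ that arrive no earlier than the edge of $h$. The half-edges with tip $w$ receive the numbers $1,\dots,d_w$. With inner sums over ordered pairs of half-edges with tip $w$, define
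$$\Pi=\frac1{2m}\sum_w\sum_{h,h'}\frac{\mathrm{far}(b_h,b_{h'})}{d_w},\qquad\Pi^*=\frac1{2m}\sum_w\sum_{h,h'}\frac{\mathrm{far}(b_h,b_{h'})}{\max(j(h),j(h'))}.$$
Clearly $\Pi\le\Pi^*$. By Corollary 8, a sketch of size $\tilde O(n^{2/3})$ estimates $\Pi$.

A streaming algorithm can estimate $\Pi^*$ in $\tilde O(\sqrt n)$ space. Use the summary with $r=2$, and start a counter for $j(h)$ whenever a half-edge $h$ is stored. (These counters are the only part that is not mergeable.) The row sums satisfy
$$\omega_h:=\sum_{h'}\frac1{\max(j(h),j(h'))}\le1+\ln\frac{d_w}{j(h)},\qquad\mathbb E_h\,\omega_h^2\le\int_0^1(1-\ln t)^2\,dt=5,$$
where $h$ is a uniform half-edge. So Lemma 7 applies to the sum defining $\Pi^*$, with $\hat b$ in place of $b$.

**Lemma 9.** $(\Pi^*)^2\le40(\Lambda+\delta_2)$.

*Proof.* Let $x\in\{\pm1\}^V$ be optimal. Let $I_w$ be the interval with endpoints $b_w$ and $b_w-\beta x_w$. For $h$ with base $u$ and tip $w$, let $\kappa_h\in[0,2]$ be the distance from $b_u$ to $I_w$. Then
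$$\kappa_h\le\mathrm{far}(b_u,b_w)+\big(x_w(b_u-b_w)\big)_+.$$
By (2), the edge's contribution to the average $\delta_2$ is $2(x_w(b_u-b_w))_+$ if $x_u\ne x_w$. It is at least $|b_u-b_w|$ otherwise. Hence $\mathbb E_h\kappa_h\le\Lambda+\delta_2$.

Since $I_w$ has length $\beta$, half-edges with a common tip satisfy $\mathrm{far}(b_h,b_{h'})\le\kappa_h+\kappa_{h'}$. Thus $\Pi^*\le2\,\mathbb E_h\kappa_h\omega_h$. Apply Cauchy–Schwarz and $\kappa_h^2\le2\kappa_h$. ∎

**Lemma 10.** There is an absolute $c\in(0,1]$ such that every graph has $\delta_1+\Pi\ge c$.

*Proof.* Take $y_v=f(b_v)$ as in Section 2. Put $g=b-Ay$ and $\psi=(1-|y|)/2$. Since $|g|\le2$, the vector $y+\psi g$ lies in $[-1,1]^V$. By (2),
$$4\,\mathrm{opt}-4\,\mathrm{val}(y)\ge2\langle g,\psi g\rangle-\langle\psi g,A\psi g\rangle\ge\langle g,\psi g\rangle.$$
Let $\nu_v$ be the law of the bias after one random walk step from $v$. Combining this inequality with (5) gives
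$$\delta_1\ge\mathbb E_v\big[\chi(b_v)+\tfrac12J(b_v,\nu_v)\big],\qquad J(a,\nu):=\mathbb E_\theta\Big[(1-|f(a)|)\Big(a-\int f\,d\nu\Big)^2\Big].$$
Also $\Pi=\mathbb E_v\iint\mathrm{far}\,d\nu_v\,d\nu_v$.

The pairs $(a,\nu)$, with $a\in[-1,1]$ and $\nu$ a probability measure on $[-1,1]$, form a compact metric space under weak convergence. The functions $\chi$, $J$ and $\iint\mathrm{far}\,d\nu\,d\nu$ are nonnegative and continuous on it. For $J$, this holds because the kernel $\mathbb E_\theta[(1-|f(a)|)(a-f(t))(a-f(t'))]$ is continuous in $(a,t,t')$, by dominated convergence.

Suppose $\delta_1+\Pi\to0$ along a sequence of graphs. Along a subsequence, $(b_v,\nu_v)$ converges in law to a random pair $(a,\nu)$ at which all three functions vanish almost surely. Draw $t$ from $\nu$. The law of $(a,t)$ is symmetric under exchanging coordinates, because this is true in every graph.

The equality $\chi(a)=0$ forces $e(a)$ to be constant in $\theta$, so $[2a-\beta,2a+\beta]\subseteq[-1,1]$. Hence $f(a)=P(a)\in(-1,1)$ for almost every $\theta$. By symmetry, the same holds for $t$. Thus $J=0$ gives $\int P\,d\nu=a$ for almost every $\theta$.

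Averaging over $\theta$ shows that $\nu$ has mean $a/2$. Consequently $\int(P(t)-2t)\,d\nu(t)=0$ for almost every $\theta$. The integrand is an $\alpha$-periodic sawtooth function of $\theta-2t$, whose Fourier coefficients at nonzero frequencies are all nonzero. So $\nu$ is uniform modulo $\beta$. Its support has diameter at most $\beta$, because $\iint\mathrm{far}\,d\nu\,d\nu=0$. Therefore $\nu$ is uniform on $[(a-\beta)/2,(a+\beta)/2]$.

Let $a_{\max}$ be the largest point in the common support of $a$ and $t$. Then $a_{\max}=(a_{\max}+\beta)/2$, so $a_{\max}=\beta$. The support of $(a,t)$ now contains $(\beta,0)$ but not $(0,\beta)$. This contradicts symmetry. ∎

**Proof of Theorem 2.** Let $Q=\Pi^*$ for the streaming algorithm and $Q=\Pi$ for the sketch. Put
$$R=\alpha(2+\Delta)+\max(c-Q,\ \Lambda/3).$$
Proposition 6 and Lemma 10 give $R\le4\,\mathrm{opt}$. Moreover,
$$R-4\alpha\,\mathrm{opt}=\alpha\delta_2+\max(c-Q,\ \Lambda/3)\ge c^2/480.$$
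This is immediate if $Q\le c/2$. Otherwise it follows from Lemma 9, which gives $\Lambda+\delta_2\ge c^2/160$.

So $R/4$ lies between $(\alpha+c^2/1920)\,\mathrm{opt}$ and $\mathrm{opt}$. Estimate $\Delta,\Lambda,Q$ to within $o(1)$, and output the resulting estimate of $R/4$ minus a sufficiently small constant. This achieves $\varepsilon_0=c^2/2000$. ∎

## 5. Approaching 1/2: proof of Theorem 4

**Lemma 11.** Let $\eta>0$, let $z=((1+\eta)I+A)^{-1}b$, and let $y_v=\tanh z_v$. Then $\mathrm{val}(y)\ge\mathrm{opt}/2-\eta/8$.

*Proof.* By (1), every $g$ satisfies
$$\mathbb E_{uv}[g_u-g_v]=\mathbb E_{uv}[(z_u+z_v)(g_u+g_v)]+2\eta\langle z,g\rangle.\tag{6}$$
For an edge $u\to v$, write $a=y_u$, $c=y_v$, $s=|a+c|$ and $L=|z_u+z_v|$. Then $s=(1+ac)\tanh L$ and $|a-c|\le1-ac$. Also $a+c$ has the same sign as $z_u+z_v$. Taking $g=y$ in (6) gives
$$8\,\mathrm{val}(y)\ge\mathbb E_{uv}[2-2ac+2Ls].\tag{7}$$

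Let $x\in\{\pm1\}^V$ be optimal. Write $x=y^2x+g$ with $g=(1-y^2)x$, and apply (6) to $g$. Since $\cosh^2z\ge2|z|$, we have $2\langle z,g\rangle\le1$. Hence
$$4\,\mathrm{opt}\le\eta+\mathbb E_{uv}\big[1-x_ux_v+a^2x_u-c^2x_v+(z_u+z_v)(g_u+g_v)\big].\tag{8}$$
It suffices to show that each edge term in (8) is at most the corresponding term in (7).

If $x_u\ne x_v$, the term in (8) is at most $2+a^2+c^2+Ls|a-c|$. The term in (7) exceeds this by
$$s\big(L(2-|a-c|)-s\big)\ge s\big(L(1+ac)-s\big)\ge0.$$

If $x_u=x_v$, the term in (8) is at most $|a^2-c^2|+L(2-a^2-c^2)$. So we need
$$2-2ac-|a^2-c^2|\ \ge\ L(2-a^2-c^2-2s).$$
The left side is at least $(1-ac)(2-s)\ge0$, which settles the case $s\ge1$. If $s<1$, the left side is at least $2-s^2>1$, while the right side is at most
$$2(1+ac)\,L(1-\tanh L)\le2\cdot\tfrac54\cdot\tfrac13<1.$$
Here we used $ac\le s^2/4$ and $L(1-\tanh L)=2L/(e^{2L}+1)\le1/3$. ∎

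**Proof of Theorem 4.** Expand $z=\sum_{k\ge0}(-1)^k(1+\eta)^{-k-1}A^kb$. Truncating at $k=\ell=O(\eta^{-1}\log(1/\eta))$ changes each coordinate by at most $\eta$.

The biases along one length-$\ell$ walk from $v$ give an unbiased estimate of the truncated sum, bounded in absolute value by $1/\eta$. Let $\tilde z_v$ average $N=\lceil\eta^{-3}\rceil$ independent such estimates. Its variance is at most $\eta$. Since $|\tanh'|,|\tanh''|\le1$, the number $\bar y_v=\mathbb E\tanh\tilde z_v$ is within $2\eta$ of $y_v$.

Take the tree consisting of one edge with $N$ paths of length $\ell$ attached at each end. On its tree walk, with the central edge at $u,v$, let
$$\Phi=\tfrac14\big(1+b_u\tanh\tilde z_u+b_v\tanh\tilde z_v-\tanh\tilde z_u\tanh\tilde z_v\big).$$
The two estimates are independent given $u,v$. So by (2) and Lemma 11,
$$\mathbb E\Phi=\mathrm{val}(\bar y)\in[\mathrm{opt}/2-O(\eta),\ \mathrm{opt}].$$
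The tree has $r=O(\eta^{-4}\log(1/\eta))$ vertices. Apply Corollary 8 with $\eta$ a small multiple of $\varepsilon$, and output the estimate minus $\eta$. ∎

## 6. From subgraph counts to lower bounds

We use the following theorem. Public coins are allowed, by Newman's theorem.

**Boolean Hidden Hypermatching [VY11].** Fix $r\ge2$, and let $N$ be a multiple of $2r$. Alice has $x\in\{0,1\}^N$. Bob has a partition of $[N]$ into $r$-sets and, for each part $F$, the bit $w_F=\theta\oplus\bigoplus_{j\in F}x_j$, where $\theta\in\{0,1\}$ is unknown. Any randomized one-way protocol from Alice to Bob that finds $\theta$ with probability $3/4$ uses $\Omega(N^{1-1/r})$ bits.

A *coloured graph* is a directed graph with edge colours in $[C]$. Isolated vertices are ignored, and subgraphs need not be induced. A connected coloured graph is *$r$-split by* $I\subseteq[C]$ if its edges with colours in $I$ form at least $r$ components. Sums and integer multiples of graphs denote disjoint unions.

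**Lemma 12.** Let $r\ge2$, and let $G_0,G_1$ be fixed coloured graphs with $\mathrm{opt}(G_0)<\rho\cdot\mathrm{opt}(G_1)$. Suppose every connected coloured graph with different numbers of copies in $G_0$ and $G_1$ is $r$-split by some $I$. Then every $\rho$-approximation sketch has size $\Omega(n^{1-1/r})$. If each $I$ can be chosen to be an initial segment of $[C]$, the bound holds for all one-pass algorithms.

*Proof.* **A sequence of swaps.** Identify a graph with the formal sum of its components, in the free abelian group on isomorphism classes of connected coloured graphs. Define
$$\partial H=\sum_{S\subseteq E(H)}(-1)^{|E(H)\setminus S|}S.$$
Möbius inversion gives $G=\sum_{S\subseteq E(G)}\partial S$. If $H$ is disconnected, then $\partial H=0$: the contribution of each component cancels on summing over the edges of another.

Let $H^0$ and $H^1$ be the disjoint unions of the subgraphs of $H$ with an even and an odd number of edges, respectively. Then $\partial H=\pm(H^1-H^0)$. By hypothesis,
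$$G_1-G_0=\sum_{j=1}^J(B_j-A_j),$$
where each $\{A_j,B_j\}$ is $\{H^0,H^1\}$ for some $r$-split $H$.

Put $P=\sum_jA_j$. Replacing each $A_j$ by $B_j$ turns $G_0+P$ into a graph isomorphic to $G_1+P$. The padding $P$ is restored, so it can be reused. Thus $kJ$ such swaps turn $kG_0+P$ into $kG_1+P$. Fix $k$ so large that $\mathrm{opt}(kG_0+P)<\rho\cdot\mathrm{opt}(kG_1+P)$.

Take $N=\Theta(n)$ copies of every graph in this sequence. Present a graph by giving its vertices uniformly random distinct names in $[n]$, and sorting its edges by colour and then by names. Say that the algorithm *accepts* if its output exceeds $\mathrm{opt}(kG_0+P)$. The acceptance probability depends only on the isomorphism class, and differs by at least $1/3$ between the two ends. So for some fixed graph $R$ and some $r$-split $H$, it differs by at least $1/(3kJ)$ between $NR+NH^0$ and $NR+NH^1$.

**The reduction.** Partition the edges of $H$ with colours in $I$ into nonempty vertex-disjoint graphs $H_1,\dots,H_r$. Choose an edge $e_i$ in each $H_i$. Since $H$ is connected, it also has an edge $e_0$ with colour outside $I$.

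For each even-sized $S\subseteq E(H)$, the players do the following on a separate set of vertices.

- For each $i\in[r]$ and $j\in[N]$, Alice makes a copy $V_{i,j}$ of $V(H_i)$. On it she places $S\cap E(H_i)$, toggling the presence of $e_i$ if $x_j=1$.
- Bob orders each part $F$. For each of its $r$ cyclic rotations $(j_1,\dots,j_r)$, he completes $V_{1,j_1},\dots,V_{r,j_r}$ to a copy of $V(H)$ with fresh vertices. On it he places the edges of $S$ with colours outside $I$, toggling $e_0$ if $w_F=1$.

Each $V_{i,j}$ is used exactly once. For each of the $N$ rotated tuples, the set of toggled edges has parity $\theta$ and does not depend on $S$. As $S$ varies, the tuple therefore produces every subgraph of parity $\theta$ exactly once. The resulting graph is $NH^\theta$.

Add the public graph $NR$, and name the vertices using public coins. Alice knows all edges with colours in $I$, and Bob knows all the others. For a sketch, Alice sends one summary per colour in $I$. For a streaming algorithm and an initial segment $I$, she sends the memory state. A constant number of independent repetitions determines $\theta$ with probability $3/4$. ∎

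We also need a standard random construction.

**Lemma 13.** For every $\delta>0$ there is $d_0$ with the following property. For all $C$ and $g$, there are perfect matchings $\pi_1,\dots,\pi_C$ on some finite set $X$, viewed as involutions, such that:

(a) their union, as a multigraph, has no cycle of length at most $g$;

(b) for all $I\subseteq[C]$ with $|I|\ge d_0$, and all $S,S'\subseteq X$,
$$\Big|\Pr_{c\in I,\,x\in X}[x\in S,\ \pi_cx\in S']-\frac{|S||S'|}{|X|^2}\Big|\le\delta.$$

*Proof.* Choose the matchings independently and uniformly, with $|X|\to\infty$. Expose the pairs one at a time. Azuma's inequality bounds the probability of an error above $\delta/2$ by $2e^{-\Omega(\delta^2|I||X|)}$. For large $d_0$, this permits a union bound over the at most $2^C4^{|X|}$ choices of $I,S,S'$.

The expected number of cycles of length at most $g$ is $O_{C,g}(1)$. For an edge $uv$ on such a cycle, choose an edge $u'v'$ of the same matching, at distance more than $g$ and on no such cycle. Replace these edges by $uv'$ and $u'v$. This destroys a short cycle and creates none. After $O_{C,g}(1)$ switches, both properties hold. ∎

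## 7. Optimality of α for sketches: proof of Theorem 3

We construct graphs with value ratio close to $\alpha$ and equal counts of every connected subgraph that does not contain three disjoint edges.

### Step 1: a continuous example

Let $X_0,X_1,X_2$ be independent and uniform on $[0,1]$. Put $s=X_1-X_0$ and $t=X_2-X_0$. The density of $(s,t)$ is $(1-\mathrm{diam}\{0,s,t\})_+$. We have
$$\mathbb Es^2=\tfrac16,\qquad\mathbb E|s-t|=\tfrac13,\qquad\mathbb E[t\mid s]=s/2.$$
Also $\mathbb E[g(s)g(t)]\ge0$ for every bounded $g$, because $s,t$ are i.i.d. given $X_0$. Writing any bounded function $y$ as $y(s)=\alpha s+g(s)$ and expanding, we obtain
$$\mathbb E[1+\beta s\,y(s)+\beta t\,y(t)-y(s)y(t)]=1+\frac{\alpha^2}{12}-\mathbb E[g(s)g(t)]\le1+\frac{\alpha^2}{12}.\tag{9}$$

From now on, condition on $s>t$. By symmetry, this does not change the left side of (9). Define
$$\phi(s,t)=\begin{cases}6(s-t)-2,&s>0>t,\\ \tfrac12\big(9(s-t)-3+\min(|s|,|t|)\big),&\text{otherwise.}\end{cases}$$
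On the support, $|\phi|\le4$, so $|\beta\phi|<1$. We claim that
$$\mathbb E[\phi\mid s]=s,\qquad\mathbb E[\phi\mid t]=-t.\tag{10}$$

For $s<0$, the conditional mean of $s-t$ is $(1+s)/3$, which gives the first identity. For $s>0$, the regions $0<t<s$ and $t<0$ have conditional probabilities $2s/(1+s)$ and $(1-s)/(1+s)$. The means of $\phi$ on them are $(5s-3)/2$ and $4s$, and the weighted average is $s$. The second identity follows from the symmetry $(s,t)\mapsto(-t,-s)$.

### Step 2: two weighted graphs

Partition $[-1,1]$ into $k$ equal intervals, and create vertices $I^+,I^-$ for each interval $I$. Given $s\in I$ and $t\in J$, draw the edge $I^+\to J^-$ with probability $(1+\beta\phi)/2$, and its reverse otherwise. Let $Y$ be the graph whose edge weights are the resulting probabilities. Put $v_*=\frac12+\frac\alpha{24}$. By (10), $Y$ has three properties.

- The biases of both $I^+$ and $I^-$ lie in $\beta I$.
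- The cut consisting of all the $I^+$ has value $(1+\beta/6)/2=v_*$.
- For an assignment with $y(I^+)=y(I^-)$ for all $I$, the quantity $4\,\mathrm{val}(y)$ equals the left side of (9). Hence $\mathrm{val}(y)\le(1+\alpha^2/12)/4=\alpha v_*$.

Add a source and a sink, and make three changes of total weight $O(1/k)$.

1. Replace each edge $u\to v$ between $I^+$ and $I^-$ by $u\to\text{sink}$ and $\text{source}\to v$. This preserves the biases.
2. Perturb the positive weights very slightly to make them rational.
3. For each $I$, equalize the biases of $I^\pm$ by adding an edge to the sink from the one with smaller bias. Raising the bias of a degree-$d$ vertex from $a$ to $a'$ costs weight $d(a'-a)/(1-a')=O(d/k)$.

Let $Z$ be obtained from the modified $Y$ by merging each pair $I^\pm$. Both graphs are loopless, and they put the same edge weight on every ordered pair of biases. Moreover,
$$\mathrm{opt}(Y)\ge v_*-O(1/k),\qquad\mathrm{opt}(Z)\le\alpha v_*+O(1/k).$$

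### Step 3: regular graphs of large girth

Scale both graphs equally to have integer weights. Replace every vertex $v$ by $d_v$ clones, spreading each edge's weight evenly over the pairs of clones. This preserves biases and the optimum, and makes all degrees 1.

Fix $\delta>0$. Scale both graphs equally again, so that all nonzero weights are integers of size at least $d_0$. We now have regular multigraphs with the same degree and the same number $C$ of edges.

Apply Lemma 13 with $g=5$. Replace the $c$-th edge $u\to v$ by the edges $(u,x)\to(v,\pi_cx)$ for $x\in X$. By (b), each optimum changes by at most $\delta$. By (a), the underlying undirected multigraphs have girth at least 6. Call the graphs obtained from $Z$ and $Y$ respectively $G_0$ and $G_1$. For large $k$ and small $\delta$,
$$\mathrm{opt}(G_0)<(\alpha+\varepsilon)\,\mathrm{opt}(G_1).\tag{11}$$

Call $(d_v^+,d_v^-)$ the *type* of $v$. The two graphs have the same *edge counts*, meaning the same number of edges for each ordered pair of types.

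### Step 4: matching paths of length two

At a vertex $w$, the *port* of an incident edge records its direction and the type of its other endpoint. Let $n_w$ be the vector of port counts at $w$, and put $\Sigma(G)=\sum_wn_wn_w^{\mathsf T}$.

Work with the ports that occur in $G_0$, or equivalently in $G_1$. Let $\mathbf 1_{\rm out}$ and $\mathbf 1_{\rm in}$ indicate the two directions. The vector $\Sigma(G)\mathbf 1_{\rm out}=\sum_wd_w^+n_w$ is determined by the edge counts, and so is $\Sigma(G)\mathbf 1_{\rm in}$. Hence the symmetric integer matrix $\Sigma(G_1)-\Sigma(G_0)$ annihilates both indicators. It follows that
$$q\big(\Sigma(G_1)-\Sigma(G_0)\big)=2\sum_j\pm z_jz_j^{\mathsf T}\tag{12}$$
for some positive integer $q$ and integer vectors $z_j$ orthogonal to both indicators.

For a positive integer vector $u$, a *spider* with profile $u$ is a tree whose centre has port vector $u$. Each neighbour of the centre is given its required type by attaching new leaves.

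Fix an integer $a>\max_j\|z_j\|_\infty$, and let $L$ be a large integer. Let $A_j$ consist of two spiders with profiles $L(a\mathbf 1\pm z_j)$. Let $B_j$ consist of two spiders with profile $La\mathbf 1$. All four centres have the same type, and the two pairs have the same total profile. So $A_j$ and $B_j$ have the same edge counts, and their non-centre vertices contribute equally to $\Sigma$. Therefore
$$\Sigma(A_j)-\Sigma(B_j)=2L^2z_jz_j^{\mathsf T}.$$

Replace each $G_i$ by $qL^2$ copies of itself. For each positive term in (12), add $A_j$ to $G_0$ and $B_j$ to $G_1$. For each negative term, do the reverse. Now both the edge counts and the matrices $\Sigma$ agree. We added only $O(L)$ edges to graphs with $\Theta(L^2)$ edges, so (11) persists for large $L$.

### Step 5: subgraph counts

Let $H$ be a connected subgraph of either graph, without three disjoint edges. Since the girth is at least 6, $H$ is a tree. By König's theorem, it has a vertex cover of size two. Thus $H$ is a path of length one or two, with extra leaves attached at its ends.

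By the girth condition, the number of extensions of an embedding of this path to an embedding of $H$ depends only on the types of its ends. Paths of length one, with specified directions and end types, are counted by the edge counts. Paths of length two are counted by the entries of $\Sigma-\mathrm{diag}(\sum_wn_w)$. So $H$ has equally many embeddings in $G_0$ and $G_1$.

The two graphs have the same number $m_0$ of edges. Replace each by the disjoint union of its $m_0!$ bijective edge colourings. Every connected subgraph now has distinct colours. If it has three disjoint edges, their colours 3-split it. Otherwise, its number of embeddings is $(m_0-|E(H)|)!$ times the uncoloured number, and is the same in both graphs. Lemma 12 with $r=3$ proves Theorem 3. ∎

## 8. A hierarchy for all streaming algorithms: proof of Theorem 5

Fix $r\ge2$ and put $T=2r+1$. We use the following observation twice.

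**Size bound.** Suppose a graph is a union of $k$ matchings, and every initial union of these matchings has fewer than $r$ components. Then it has at most $r2^{k+1}$ vertices. Indeed, adding a matching takes the vertex count from $v$ to at most $2v+2r$.

### Schemes and patterns

A *scheme* is a finite set with involutions $\sigma_1,\dots,\sigma_T$ and a collection of vertex-disjoint directed edges, called *arcs*. It is *lazy* if each point is moved by at most $r$ of the involutions.

A *pattern* is a tree whose edges have *phases* in $\{0,\dots,T\}$. Its phase-0 edges are directed and are also called arcs. A homomorphism $f$ from a pattern to a scheme maps arcs to arcs, and satisfies $f(v)=\sigma_tf(u)$ on each edge $uv$ of phase $t\ge1$.

A pattern is *reduced* if adjacent edges have different phases and every vertex of degree one lies on an arc. Let $\mathcal F$ consist of the reduced patterns, up to isomorphism, with fewer than $r$ arcs and at most $r2^{T+2}$ vertices. It includes the single vertex and the single arc.

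**Lemma 14.** The vectors $(\hom(F,Z))_{F\in\mathcal F}$, for lazy schemes $Z$, span $\mathbb Q^{\mathcal F}$.

*Proof.* Suppose $\sum_Fc_F\hom(F,Z)=0$ for every lazy $Z$. Among patterns with nonzero coefficient, choose $F^*$ with the most edges.

For $S\subseteq E(F^*)$, let $Z_S$ be the scheme on $V(F^*)$ whose arcs and transpositions are the edges in $S$. Each branch at a vertex of $F^*$ contains an arc. So all degrees are below $r$, and $Z_S$ is lazy.

For $F$ with $c_F\ne0$, consider
$$\sum_{S\subseteq E(F^*)}(-1)^{|E(F^*)\setminus S|}\hom(F,Z_S).\tag{13}$$
Fix a map $f:V(F)\to V(F^*)$ that is a homomorphism for some $S$. Each edge of $F$ constrains at most one edge of $F^*$. It requires that edge to be present if it maps onto it. It can require an edge to be absent only if the phase is positive and its two ends have the same image.

The contribution of $f$ to (13) cancels unless every edge of $F^*$ is constrained. In that case every arc of $F^*$ is the image of an edge. The image of $F$ is then a connected subgraph containing all leaves of $F^*$, so it is all of $F^*$. Since $|E(F)|\le|E(F^*)|$, the map $f$ is an isomorphism.

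Thus (13) is $|\mathrm{Aut}(F^*)|$ for $F=F^*$, and zero otherwise. This forces $c_{F^*}=0$, a contradiction. ∎

Let $U$ be the scheme with two points, one arc, and every $\sigma_t$ swapping the points. Homomorphism counts add over disjoint unions. By Lemma 14, there are lazy schemes $Z_0,Z'$ and a positive integer $q$ such that $Z_0$ and $qU+2Z'$ have the same counts on $\mathcal F$.

Let $\tilde Z'$ be the bipartite double cover of $Z'$. Its points are $(v,\pm)$, and every arc and involution also flips the sign. Since patterns are trees, $\hom(F,\tilde Z')=2\hom(F,Z')$. Hence $Z_0$ and $Z_1:=qU+\tilde Z'$ have the same counts on $\mathcal F$. In particular, they have the same number $\nu$ of points and the same number $a\le\nu$ of arcs.

### The graphs

Choose a small rational $\lambda\in(0,1)$, and put $\delta=\lambda^2$. Choose integers $d$ and $h=\lambda d\ge d_0$, with $d_0$ from Lemma 13. Use $C=h+Td$ colours: first $h$ colours of phase 0, then $d$ colours for each of the phases $1,\dots,T$ in order. Take $X$ from Lemma 13 with $g=r2^{C+1}$.

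Define $G_i$ on $Z_i\times X$ by the following edges of colour $c$:

- if $c$ has phase 0, the edges $(u,x)\to(v,\pi_cx)$ for all arcs $u\to v$ and all $x$;
- if $c$ has phase $t\ge1$, the edges $(v,x)\to(\sigma_tv,\pi_cx)$ for all $v$ and $x$.

Edges of positive phase come in antiparallel pairs. Both graphs have $|X|(Td\nu+ha)$ edges.

**Values.** In $Z_1$, select one layer of $\tilde Z'$ and the tail of the arc in every copy of $U$. The corresponding cut of $G_1$ takes half of the positive-phase edges, half of the phase-0 edges over $\tilde Z'$, and all phase-0 edges over $qU$. Thus
$$\mathrm{opt}(G_1)\ge\frac12+\frac{qh}{2(Td\nu+ha)}\ge\frac12+\frac{\lambda}{2(T+1)\nu}.$$

For a cut of $G_0$, let $y_v$ be its average sign on $\{v\}\times X$. Laziness and $y_uy_v\ge-(y_u^2+y_v^2)/2$ give $\sum_{t,v}y_vy_{\sigma_tv}\ge(T-2r)\sum_vy_v^2=\sum_vy_v^2$. Since arcs are disjoint,
$$d\sum_{t,v}(1+y_v)(1-y_{\sigma_tv})+h\sum_{u\to v}(1+y_u)(1-y_v)\le Td\nu+ha+\sum_v\big(2h|y_v|-dy_v^2\big).$$
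The last sum is at most $\nu d\lambda^2$. By Lemma 13(b), $\mathrm{opt}(G_0)\le1/4+2\lambda^2$.

The numbers $T$ and $\nu$ depend only on $r$. For small $\lambda$, we therefore have $\mathrm{opt}(G_0)<(1/2-\varepsilon)\,\mathrm{opt}(G_1)$ for some $\varepsilon>0$.

**Subgraph counts.** Let $H$ be a connected coloured subgraph of either graph that is not $r$-split by any initial segment. Regard an antiparallel pair as one edge. Each colour class is then a matching, so the size bound gives $|V(H)|\le g$.

Paths and cycles of $H$ project to non-backtracking walks in $X$. By Lemma 13(a), $H$ is a tree, and every colour-preserving homomorphism $H\to G_i$ is injective. The number of embeddings is therefore $|X|\hom(F_H,Z_i)$, where $F_H$ is the pattern recording the phases of $H$.

We now simplify $F_H$ without changing its homomorphism count in any scheme. Whenever adjacent edges $uv,uv'$ have the same positive phase, or are arcs both entering or both leaving $u$, identify $v$ with $v'$ and merge the two edges. If one arc enters and another leaves a vertex, both counts are zero and we are done.

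Otherwise the process ends with a tree in which every phase is a matching. Identification does not increase the number of components of any initial union of phases. So this tree has fewer than $r$ arcs and, by the size bound, at most $r2^{T+2}$ vertices. Repeatedly deleting leaves that do not lie on arcs also preserves the counts, and produces a member of $\mathcal F$.

Thus $H$ has equally many copies in $G_0$ and $G_1$. The streaming case of Lemma 12 proves Theorem 5. ∎
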